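\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large Sharp Dimension-Free Well-Posedness and a Bismut-Elworthy-Li Formula for Fractional SDE's with Supercritical Divergence-Free Drift}

\bigskip\bigskip

{\large Abstract}
\end{center}

We study SDE's on the $d$-dimensional torus with additive fractional Brownian noise of Hurst parameter $H<1/2$, a divergence-free drift in $L^q_tW^{-s,p}_x$, where $1<q\le p<\infty$ and $s\geq0$, and a bounded initial density. In a class of energy solutions we determine exactly, endpoints included, the exponents for which existence, uniqueness in law and strong well-posedness hold. Uniqueness in law holds if and only if $1/q+Hs\le 1-H$ and $s\le 1/(2H)$. For strong well-posedness the second inequality becomes $s\le 1/(2H)-1$. Thus the dimensional term $Hd/p$ of the usual scaling condition disappears. Throughout the uniqueness range we obtain Bismut-Elworthy-Li formulas of all orders up to $1/(2H)$, with bounds that do not depend on the drift.

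The proofs rest on an energy inequality: along any incompressible drift, fractional Brownian motion gives the same gain of regularity as the hyperviscosity $(-\Delta)^{1/(2H)}$, although no Fokker-Planck equation is available.

\bigskip

\emph{keywords}: regularization by noise, fractional Brownian motion, supercritical drift, energy solutions, Bismut-Elworthy-Li formula

\emph{Mathematics Subject Classification} (2020): 60H50, 60H10, 60G22.

\section{Introduction}

Many sensitivities, among them the delta of an option, are derivatives of an expectation $E[\Phi(X_T^x)]$ with respect to the starting point of a stochastic differential equation. A Bismut-Elworthy-Li formula (BEL-formula) expresses such a derivative as $E[\Phi(X_T^x)\pi]$, with a weight $\pi$ that does not depend on $\Phi$. See \cite{Bi}, \cite{EL}, \cite{F}. Amine, Coffie, Harang and Proske \cite{ACHP} proved a formula of this kind for
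\begin{equation}
dX_t=b(t,X_t)\,dt+dB_t,\qquad 0\le t\le T, \label{SDE}
\end{equation}
where $B$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H<\frac1{2(d+2)}$ and $b$ is bounded and integrable. Their weight is built from the derivative of the flow constructed in \cite{BNP}. Their result leads to two questions. How singular may $b$ be for a given $H$, and must the answer deteriorate with the dimension? Does the noise still smooth expectations when there is no flow to differentiate?

Much is now known about the first question. For $b\in L^q_tW^{-s,p}_x$ the noise dominates at small scales when
\begin{equation}
\frac1q+\frac{Hd}p+Hs<1-H. \label{scaling}
\end{equation}
Catellier and Gubinelli \cite{CG} and Galeati and Gerencs\'er \cite{GG} proved strong well-posedness for $b\in L^q_tC^{-s}_x$ with $1/\min(q,2)+Hs<1-H$. Hess-Childs and Rowan \cite{HR} constructed explosively unstable examples for $s>\frac1{2H}-1$. Butkovsky and Mytnik \cite{BM} proved uniqueness in law for $b\in C^{-s}$ with $s<\frac1{2H}-\frac12$. For $s=0$, Butkovsky, L\^e and Matsuda \cite{BLM} obtained strong well-posedness under (\ref{scaling}) and two further integrability conditions; see also \cite{GY}. All these results lie within (\ref{scaling}). Beyond it weak solutions may still exist \cite{BG}, but for general drifts uniqueness fails \cite{GG}.

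For Brownian noise one can go beyond the scaling condition when $\operatorname{div}b=0$, as in fluid mechanics. See Zhang and Zhao \cite{ZZ}, Hao and Zhang \cite{HZ}, and Gr\"afner and Perkowski \cite{GP}. The last paper proves uniqueness in law of energy solutions for drifts in $L^p_t\mathcal B^{-s}_{p,1}$ with $p>2$ and $2/p+s\le1$. This theory relies on the energy estimate for the Kolmogorov equation, in which the drift cancels. For $H\neq\frac12$ the solution is not Markovian, and the uniqueness proofs cited above treat the drift as a perturbation of the noise.

In this paper we develop a supercritical theory for every $H<\frac12$ and find its exact range. Let $b\in L^q_tW^{-s,p}_x$ be periodic and divergence-free, with $1<q\le p<\infty$ and $s\ge0$. We prove that the following conditions are necessary and sufficient for the corresponding property to hold for all such $b$:
\begin{align}
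&\text{existence:}&& \frac1q+Hs\le1,&& s\le\frac1{2H}; \tag{I}\label{I}\\
&\text{existence and uniqueness in law:}&& \frac1q+Hs\le1-H,&& s\le\frac1{2H}; \tag{II}\label{II}\\
&\text{strong well-posedness:}&& \frac1q+Hs\le1-H,&& s\le\frac1{2H}-1. \tag{III}\label{III}
\end{align}
The dimension does not appear. For example, every incompressible velocity field in $L^2_{t,x}$ gives a strongly well-posed equation for all $H<\frac12$, whereas (\ref{scaling}) would require $H<\frac1{d+2}$. We also answer the second question in this setting. BEL-formulas of all orders up to $\frac1{2H}$ hold throughout (\ref{II}), and so also for drifts which admit no strong solution.

The basic estimate is that the density $\mu_t$ of $X_t$ satisfies
\begin{equation}
\int_0^T\|\mu_t\|^2_{W^{1/(2H),2}}\,dt\le C(H,T)\,\|\mu_0\|_{L^2}^2 \label{energy}
\end{equation}
for every smooth divergence-free $b$, however large. To prove it we use that for $H<\frac12$ the noise is a superposition of independent \emph{reversible} Ornstein-Uhlenbeck processes, for which an incompressible drift is an antisymmetric perturbation. To obtain uniqueness we need a substitute for the independence of past and future increments. We use the fact that the angle between them is positive, which allows a fixed fraction of each to be resampled independently.

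Several tools are borrowed. Ornstein-Uhlenbeck representations of fractional Brownian motion go back to \cite{CC}, and the angle between past and future to \cite{HS}. The martingale argument is that of Lyons and Zheng \cite{LZ}; see also \cite{KV}, and \cite{GJ}, \cite{GP} for its use with energy solutions. We work with conditional laws given the noise, as in \cite{LR}, and with the logarithmic functional of Crippa and De Lellis \cite{CD}. Our counterexamples adapt the mixing idea of Depauw \cite{De} and the random drifts of \cite{HR}.

As in the theory of DiPerna and Lions \cite{DL}, our statements concern initial laws with a density. They do not contain the subcritical results above, which allow compressible drifts and every starting point. Uniqueness is proved among energy solutions. For drifts in $L^p_{t,x}$ with $p>\frac1{1-H}$ we show that the energy condition holds automatically.

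Section 2 contains the energy estimate and the main result, Theorem \ref{main}. Section 3 proves that the conditions are necessary. The BEL-formula is Theorem \ref{BEL} in Section 4. Section 5 treats velocity fields of finite energy, and the Appendix collects the Gaussian and analytic lemmas.

\section{Existence and uniqueness of solutions}

Throughout, $d\ge2$, $H\in(0,\frac12)$ and
\[
\sigma:=\frac1{2H}>1 .
\]
The components of $B$ are independent centered Gaussian processes with $B_0=0$ and $E|B^i_t-B^i_r|^2=|t-r|^{2H}$. The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure, with pairing $\langle\cdot,\cdot\rangle$. Solutions take values in $\R^d$ and start in $[0,2\pi)^d$. Their densities are always understood modulo $2\pi$.

We write $W^{s,p}$ for the Bessel potential space on $\T^d$, with norm $\|f\|_{s,p}=\|(1-\Delta)^{s/2}f\|_p$. Further, $P_\varepsilon=e^{\varepsilon\Delta}$, $(\Delta_j)_{j\ge0}$ are Littlewood-Paley blocks, $\|f\|_{\mathcal B^s_{1,1}}=\sum_j2^{js}\|\Delta_jf\|_1$, and $L^q_T\mathcal X=L^q([0,T];\mathcal X)$. We need the spaces
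\begin{gather*}
\cD^s_{q,p}=\{b\in L^q_TW^{-s,p}:\operatorname{div}b=0\},\\
\cE=L^1_TL^1+L^2_TW^{-\sigma,2},\qquad
\cE^1=L^1_T\mathcal B^1_{1,1}+L^2_TW^{1-\sigma,2}.
\end{gather*}
The last two are normed by the infimum over decompositions $f=f_1+f_2$. Call a function \emph{elementary} if it is a trigonometric polynomial in $x$ with coefficients smooth in $t$. If $f$ itself belongs to the first summand space, the infimum may be restricted to elementary $f_2$. Indeed, one replaces $f_2$ by $P_\varepsilon f_2$ and then approximates the latter.

A \emph{smooth drift} is a divergence-free field belonging to $L^\infty_TC^k$ for all $k$. For such a drift and any continuous driving path, (\ref{SDE}) generates a flow of volume-preserving diffeomorphisms. The flow depends continuously on the path, and its spatial derivatives are bounded independently of the path.

For functionals $F$ of the noise and $\theta\in(0,1)$, the Mehler operator is
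\[
M_\theta F(w)=E\big[F(\theta w+\sqrt{1-\theta^2}\,B)\big].
\]
It is a contraction on $L^1$ and $L^2$ of the law of $B$. It multiplies the $n$-th Wiener chaos by $\theta^n$, so it is injective on $L^2$. See \cite[Section 1.4]{Nu}.

\begin{definition}\label{def}
Let $b\in L^1_TW^{-m,2}$ for some $m$, with $\operatorname{div}b=0$. An \emph{energy solution} of (\ref{SDE}) is a continuous process $X$ together with a fractional Brownian motion $B$, on some probability space, with the following properties.
\begin{itemize}
\item[(E1)] For every $t$, $X|_{[0,t]}$ and $B$ are conditionally independent given $B|_{[0,t]}$.
\item[(E2)] There is a constant $L$ such that for every $t$ the conditional law of $X_t$ given $B$ has a density bounded by $L$.
\item[(E3)] Let $r<T$ and let $G$ be a bounded continuous functional of $X|_{[0,r]}$. For $t\ge r$ define $\rho^G_t$ by $\langle\rho^G_t,\phi\rangle=E[G\phi(X_t)\,|\,B]$. Then
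\[
E\int_r^T\|M_\theta\rho^G_t\|^2_{\sigma,2}\,dt<\infty\qquad\text{for all }\theta\in(0,1).
\]
\item[(E4)] Put $Y=X-B$. For $\phi(y)=y_i$, $1\le i\le d$, and for $\phi(y)=e^{ik\cdot y}$, $k\in\Z^d$,
\[
\lim_{\varepsilon\to0}E\sup_{t\le T}\Big|\phi(Y_t)-\phi(Y_0)-\int_0^tP_\varepsilon b(r,X_r)\cdot\nabla\phi(Y_r)\,dr\Big|=0 .
\]
\end{itemize}
Uniqueness in law refers to the law of $(X,B)$. The solution is \emph{strong} if $X$ is a measurable function of $(X_0,B)$.
\end{definition}

Condition (E1) is the usual non-anticipation property. It implies that $X_0$ is independent of $B$ and that strong solutions are adapted. Condition (E2) is the compression bound of DiPerna-Lions theory, and (E4) is the equation together with its chain rule. By (E1) and (E2), $\rho^G_t$ is a functional of $B|_{[0,t]}$ and $|\rho^G_t|\le L\|G\|_\infty$. Condition (E3) asks that this density have finite energy, in the sense of (\ref{energy}), once part of the noise has been averaged out.

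\bigskip

We begin with an estimate for Markovian noise. Let $Z=(Z^1,\dots,Z^n)$ consist of independent stationary $\R^d$-valued Ornstein-Uhlenbeck processes with rates $\lambda_i>0$. The invariant law $\gamma$ of $Z$ is standard Gaussian and its generator is $S=\sum_i\lambda_i(\Delta_{z_i}-z_i\cdot\nabla_{z_i})$. Put
\[
\cG F=(F,\sqrt{\lambda_1}\nabla_{z_1}F,\dots,\sqrt{\lambda_n}\nabla_{z_n}F).
\]

\begin{lemma}\label{fb}
Let $\beta(t,y,z)$ be bounded and measurable, with bounded derivatives in $(y,z)$, and divergence-free in $y\in\T^m$. Let $\dot V_t=\beta(t,V_t,Z_t)$, where under $P$ the variable $V_0$ is uniform and independent of $Z$. For a smooth bounded function $F$ with bounded derivatives set
\[
J=\sup_{t\le T}\Big|\int_0^t(1-S)F(r,V_r,Z_r)\,dr\Big|,\qquad Q=\int_0^T|\cG F|^2(r,V_r,Z_r)\,dr .
\]
Then $EJ^2\le C\,EQ$. Moreover, for every probability measure $\tilde P\le KP$,
\begin{equation}
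\tilde EJ\le C(1+\log K)^{1/2}(\tilde EQ)^{1/2}. \label{entropy}
\end{equation}
The constant $C$ depends only on $T$.
\end{lemma}

\begin{proof}
We may take $F$ real. For each path of $Z$ the flow of $\beta$ preserves volume, so each $V_t$ is uniform and independent of $Z$. The reversed process $Z_{T-\cdot}$ has the law of $Z$ and is independent of $V_T$, and $V_{T-\cdot}$ is adapted to the filtration generated by $V_T$ and $Z_{T-\cdot}$. We can therefore apply It\^o's formula to $F(t,V_t,Z_t)$ in both directions of time. Under reversal $\partial_t+\beta\cdot\nabla_y$ changes sign and $S$ does not. Adding the two formulas gives
\[
-2\int_0^tSF(r,V_r,Z_r)\,dr=N_t+\hat N_T-\hat N_{T-t},
\]
where $N$ and $\hat N$ are continuous martingales, each in its own filtration, with brackets at most $2Q$. Hence $J\le(TQ)^{1/2}+\sup|N|+\sup|\hat N|$, and Doob's inequality gives the first claim.

For $\eta,u>0$ the exponential martingale inequality gives $P(\eta\sup|N|-\eta^2Q>u)\le2e^{-u}$. Under $\tilde P$ this event has probability at most $\min(1,2Ke^{-u})$. Integrating in $u$,
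\[
\tilde E\sup|N|\le\eta\tilde EQ+\eta^{-1}(1+\log2K).
\]
The same holds for $\hat N$. Optimizing in $\eta$ proves (\ref{entropy}).
\end{proof}

\begin{theorem}[Energy estimate]\label{trick}
Let $b$ be a smooth drift, $\nu\in(0,1]$, and $w$ a continuous path with $w_0=0$. Let $X$ solve (\ref{SDE}) with driving path $w+\nu B$, where $X_0$ is uniform and independent of $B$. Put $Y=X-w-\nu B$ and, for $k\in\Z^d$,
\[
J(f)=\sup_{t\le T}\Big|\int_0^tf(r,X_r)e^{ik\cdot Y_r}\,dr\Big| .
\]
There is a constant $C=C(H,T,\nu)$ such that
\begin{align}
EJ(f)^2&\le C\|f\|^2_{L^2_TW^{-\sigma,2}},&& f\in L^2_TL^2, \label{L2}\\
EJ(f)&\le C\|f\|_{\cE},&& f\in L^1_TL^1. \label{L1}
\end{align}
In particular, (\ref{energy}) holds for every smooth drift.
\end{theorem}

\begin{proof}
Translating $b(t,\cdot)$ and $f(t,\cdot)$ by $w_t$, we may assume $w=0$. Since $X_t$ is uniform, $EJ(f)\le\|f\|_{L^1_TL^1}$ and $EJ(f)^2\le T\|f\|^2_{L^2_TL^2}$. Both estimates therefore follow from (\ref{L2}) for elementary $f$.

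Because $2H<1$, we have $t^{2H}=c_H\int_0^\infty(1-e^{-\lambda t})\lambda^{-1-2H}d\lambda$ with $c_H>0$. Lower Riemann sums provide $a_i,\lambda_i>0$, $i\le n$, depending on $n$, such that
\[
\varsigma_n(t):=2\sum_{i\le n}a_i^2(1-e^{-\lambda_it})\le\nu^2t^{2H},\qquad \varsigma_n(t)\to\nu^2t^{2H}\quad(t\ge0).
\]
Write $a\cdot z=\sum_ia_iz_i$. The Gaussian process $B^n=a\cdot(Z-Z_0)$ has stationary increments with variance function $\varsigma_n$. By Kolmogorov's criterion it converges in law to $\nu B$ in $C([0,T];\R^d)$. As $J(f)$ is a bounded continuous function of the driving path, it suffices to bound $\limsup_nEJ(f)^2$ for the equation driven by $B^n$.

Define
\[
\chi_f(t,y,z)=\int_0^\infty e^{-u}E[f(t,y+a\cdot Z_u)\,|\,Z_0=z]\,du .
\]
This function is smooth and bounded with bounded derivatives, and $(1-S)\chi_f=f(t,y+a\cdot z)$. Testing this identity against $\chi_f$ gives
\[
\iint|\cG\chi_f|^2\,dy\,d\gamma=\sum_{l\in\Z^d}|\hat f(t,l)|^2\int_0^\infty e^{-u-|l|^2\varsigma_n(u)/2}\,du .
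\]
Since $\int_0^\infty\exp(-u-\nu^2|l|^2u^{2H}/2)\,du\le C(1+|l|^2)^{-\sigma}$, we obtain
\begin{equation}
\limsup_{n\to\infty}\int_0^T\!\!\iint|\cG\chi_f|^2\,dy\,d\gamma\,dt\le C\|f\|^2_{L^2_TW^{-\sigma,2}}. \label{corr}
\end{equation}
The process $V=X-a\cdot Z$ solves $\dot V=b(t,V+a\cdot Z)$, and $V_0$ is uniform and independent of $Z$. Also $e^{ik\cdot Y_t}=e^{ik\cdot(a\cdot Z_0)}e^{ik\cdot V_t}$. Lemma \ref{fb} with $F=e^{ik\cdot y}\chi_f$ and (\ref{corr}) now give (\ref{L2}).

Finally, take $w=0$ and $\nu=1$. The solution with initial density $\mu_0$ satisfies $\int_0^T\langle\mu_t,f_t\rangle dt=E[\mu_0(X_0)\int_0^Tf(t,X_t)dt]$. So (\ref{energy}) follows from (\ref{L2}) by duality.
\end{proof}

The next three results give existence, uniqueness in law and strong solvability, respectively.

\begin{proposition}\label{exist}
Let $b_n$ be smooth drifts with $b_n\to b$ in $\cE$. Let $X^n$ be the corresponding solutions, with a common initial density bounded by $L$. Then the laws of $(X^n,B)$ are tight. Every limit point is an energy solution for $b$ which satisfies (E2) with this $L$, and
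\begin{equation}
E\int_r^T\|M_\theta\rho^G_t\|^2_{\sigma,2}\,dt\le C(H,T,\theta)L^2\|G\|_\infty^2 . \label{univ}
\end{equation}
\end{proposition}

\begin{proof}
Write
\[
Y^n_t=X_0+\int_0^tb_m(r,X^n_r)\,dr+\int_0^t(b_n-b_m)(r,X^n_r)\,dr .
\]
For fixed $m$ the first integral is Lipschitz, uniformly in $n$. By (\ref{L1}) the supremum of the second has expectation at most $CL\|b_n-b_m\|_\cE$. This proves tightness.

Let $(X,B)$ be the limit of a subsequence. The law of $B$ is fixed, so $E[\Psi(B)F(X^n)]\to E[\Psi(B)F(X)]$ for bounded measurable $\Psi$ and bounded continuous $F$. Hence (E1) and (E2) pass to the limit, and the densities $\rho^{G,n}$ associated with $X^n$ converge to $\rho^G$ weakly in $L^2$ of $(w,t,x)$.

For each path $w$ we have $\langle M_\theta\rho_t^{G,n}(w),\phi\rangle=E[G\phi(X_t^n)]$, where on the right the driving path is $\theta w+\sqrt{1-\theta^2}B$. Thus (\ref{L2}) and duality give (\ref{univ}) for $\rho^{G,n}$. Weak lower semicontinuity gives it for $\rho^G$.

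For $X^n$, the expression inside the supremum in (E4) is $|\int_0^t(b_n-P_\varepsilon b)(r,X_r^n)\cdot\nabla\phi(Y^n_r)dr|$. The supremum in (E4) is a continuous functional of $(X,B)$. By (\ref{L1}) and Fatou's lemma, its expectation for the limit is at most $C_\phi L\|b-P_\varepsilon b\|_\cE$, which tends to $0$.
\end{proof}

\begin{lemma}\label{dual}
Assume (\ref{II}), and let $(X,B)$ be an energy solution for $b\in\cD^s_{q,q}$. Let $\rho=\rho^G$ be as in (E3), with $|\rho|\le1$, and let $r<\tau\le T$. Let $b'$ be a smooth drift and $\Phi$ a trigonometric polynomial with $|\Phi|\le1$. Put $U_t(x)=\Phi(X'^{\,t,x}_\tau)$, where $X'^{\,t,x}$ is the solution with drift $b'$ and noise $B$ started from $x$ at time $t$. Then
\[
E\big|M_{1/\sqrt2}\big(\langle\rho_\tau,\Phi\rangle-\langle\rho_r,U_r\rangle\big)\big|
\le C\|b-b'\|_{L^q_TW^{-s,q}}\Big(1+E\int_r^\tau\|M_\theta\rho_t\|^2_{\sigma,2}\,dt\Big)^{1-1/q},
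\]
where $C=C(H,d,q,s,T)$ and $\theta=\theta(H)<1$ is given by Lemma \ref{decouple}.
\end{lemma}

\begin{proof}
Fix a path $w$, and let $X'$ have drift $b'$, driving path $\theta w+\sqrt{1-\theta^2}B$ and uniform initial law. Given the noise, $X'_t$ is uniform and $\Phi(X'_\tau)=U_t(X'_t)$. Hence
\[
\int_0^\tau\langle M_\theta U_t(w),f_t\rangle\,dt=E\Big[\Phi(X'_\tau)\int_0^\tau f(t,X'_t)\,dt\Big],
\]
and (\ref{L2}) gives, with $C$ independent of $b'$ and $w$,
\begin{equation}
\int_0^\tau\|M_\theta U_t(w)\|^2_{\sigma,2}\,dt\le C. \label{back}
\end{equation}

The function $\tilde U_t(y)=U_t(y+B_t)$ satisfies $\partial_t\tilde U_t(y)=-(b'\cdot\nabla U_t)(y+B_t)$. Let $\Pi$ be the Fej\'er mean of order $K$. Then $\Pi\tilde U$ is a trigonometric polynomial whose coefficients are bounded and Lipschitz in $t$, with deterministic bounds. By (E4) and an integration by parts in time, the chain rule of (E4) applies to $\Pi\tilde U_t(Y_t)=\Pi U_t(X_t)$. Multiplying by $G$ and conditioning on $B$, we get
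\begin{align}
\langle\rho_\tau,\Pi\Phi\rangle-\langle\rho_r,\Pi U_r\rangle
={}&\lim_{\varepsilon\to0}\int_r^\tau\langle\rho_t,g^\varepsilon_t\cdot\nabla\Pi U_t\rangle\,dt \notag\\
&+\int_r^\tau\langle\rho_t,b'\cdot\nabla\Pi U_t-\Pi(b'\cdot\nabla U_t)\rangle\,dt, \label{id}
\end{align}
where $g^\varepsilon=P_\varepsilon b-b'$ and the limit is in $L^1(\Omega)$. The derivatives of $U$ have deterministic bounds, so the last integral tends to zero uniformly as $K\to\infty$.

Now $\rho_t$ depends only on the increments of $B$ before $t$, and $U_t$ only on those after $t$. We apply Lemma \ref{decouple}, then Lemma \ref{flux} and Jensen's inequality. Since $\Pi$ is a contraction on $L^\infty$ and on $W^{\sigma,2}$, this yields
\begin{align*}
E\big|M_{1/\sqrt2}\langle\rho_t,g_t^\varepsilon\cdot\nabla\Pi U_t\rangle\big|
&\le E\big|\langle M_\theta\rho_t(w^-),g_t^\varepsilon\cdot\nabla\Pi M_\theta U_t(w^+)\rangle\big|\\
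&\le C\|g^\varepsilon_t\|_{-s,q}\big(1+E\|M_\theta\rho_t\|_{\sigma,2}^2+E\|M_\theta U_t\|^2_{\sigma,2}\big)^{1-1/q}.
\end{align*}
Apply $M_{1/\sqrt2}$ to (\ref{id}) and use H\"older's inequality in $t$ together with (\ref{back}). The claim follows on letting $\varepsilon\to0$ and then $K\to\infty$.
\end{proof}

Let $|y|_*^2=\sum_i2(1-\cos y_i)$. Then $|x-x'|_*$ is a metric on $\T^d$, equivalent to the usual one.

\begin{lemma}\label{two}
Let $b,b'$ be smooth drifts with $\|b-b'\|_\cE\le\varepsilon$, where $0<\varepsilon\le\frac12$. Let $X,X'$ be the solutions with the same noise and the same uniformly distributed initial value. Then
\[
P\Big(\sup_{t\le T}|X_t-X'_t|_*>2\sqrt\varepsilon\Big)\le C(H,d,T)\,\frac{1+\|b\|_{\cE^1}}{\sqrt{\log(1/\varepsilon)}} .
\]
\end{lemma}

\begin{proof}
Let $\bar X$ be the solution with drift $b$ started at $X_0+\varepsilon\zeta$, where $\zeta$ is uniform on $[0,1]^d$ and independent of $(X_0,B)$. Put $\ell(y)=\log(1+|y|_*^2/\varepsilon^2)$, so that $|\nabla\ell(y)|\le2\min(|y|_*^{-1},\varepsilon^{-1})$. We claim that
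\begin{equation}
E\sup_{t\le T}\ell(\bar X_t-X'_t)\le CR\sqrt{\log(1/\varepsilon)},\qquad R:=1+\|b\|_{\cE^1}. \label{log}
\end{equation}
The case $b'=b$ gives the same bound for $\bar X-X$. Since $\ell(y)\ge\log(1/\varepsilon)$ when $|y|_*>\sqrt\varepsilon$, the lemma then follows from Markov's inequality.

Write $b=u+v$ and $b-b'=f+g$, with $v,g$ elementary and
\[
\|u\|_{L^1_T\mathcal B^1_{1,1}}+\|v\|_{L^2_TW^{1-\sigma,2}}\le R,\qquad \|f\|_{L^1_TL^1}+\|g\|_{L^2_TW^{-\sigma,2}}\le2\varepsilon .
\]
We have $\ell(\bar X_0-X_0')\le\log(1+d)$ and
\[
\frac d{dt}\ell(\bar X-X')=\big[u(\bar X)-u(X')+f(X')\big]\cdot\nabla\ell+\big[v(\bar X)-v(X')+g(X')\big]\cdot\nabla\ell .
\]
Both $\bar X_t$ and $X'_t$ are uniform. By Lemma \ref{lusin}(b), the first term contributes at most $CR$ to (\ref{log}).

To treat the second term we replace $B$ by $B^n$, as in the proof of Theorem \ref{trick}. The pair $(V,V')=(\bar X-a\cdot Z,X'-a\cdot Z)$ then solves an equation on $\T^{2d}$ with a divergence-free field. Our probability measure is at most $K=(2\pi/\varepsilon)^d$ times the one under which $\bar X_0$, $X'_0$ and $Z$ are independent. The second term equals $(1-S)F(t,V,V',Z)$, where
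\[
F(t,y,y',z)=\big[\chi_v(t,y,z)-\chi_v(t,y',z)+\chi_g(t,y',z)\big]\cdot\nabla\ell(y-y').
\]
Let $m(t,y,z)$ be the maximal function in $y$ of $|\nabla_y\cG\chi_v|=|\cG\chi_{\nabla v}|$. By Lemma \ref{lusin}(a),
\[
|\cG F|\le C\big(m(t,y,z)+m(t,y',z)+\varepsilon^{-1}|\cG\chi_g|(t,y',z)\big),
\]
with $C$ independent of $n$. Each term involves only one of the two particles, and under our measure both $(V_t,Z_t)$ and $(V'_t,Z_t)$ have law $dy\otimes\gamma$. The maximal inequality and (\ref{corr}) give
\[
\limsup_{n\to\infty}E\int_0^T|\cG F|^2(t,V_t,V'_t,Z_t)\,dt\le CR^2 .
\]
Now (\ref{entropy}) proves (\ref{log}).
\end{proof}

We can now state the main result.

\begin{theorem}[Sharp well-posedness]\label{main}
Let $H\in(0,\frac12)$, $d\ge2$, $1<q\le p<\infty$ and $s\ge0$. Consider the following statements, each required for all $b\in\cD^s_{q,p}$ and all initial laws with bounded density.
\begin{itemize}
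\item[(i)] An energy solution of (\ref{SDE}) exists.
\item[(ii)] An energy solution exists and is unique in law.
\item[(iii)] An energy solution exists, is unique in law, and is strong.
\end{itemize}
Then (i) is equivalent to (\ref{I}), (ii) is equivalent to (\ref{II}), and (iii) is equivalent to (\ref{III}).

Under (\ref{II}), the solution is the limit in law of the solutions for any smooth drifts converging to $b$ in $\cE$. Moreover, let $\mu_t,\mu'_t$ be the densities of the solutions for $b,b'\in\cD^s_{q,p}$ with the same initial density $\mu_0$. Then
\begin{equation}
\sup_{t\le T}\|\mu_t-\mu_t'\|_1\le C(H,d,q,s,T)\,\|\mu_0\|_\infty\,\|b-b'\|_{L^q_TW^{-s,q}} . \label{stab}
\end{equation}
\end{theorem}

\begin{remark}
Statement (iii) includes pathwise uniqueness, since all solutions are then the same function of $(X_0,B)$. The constant in (\ref{stab}) does not depend on the size of $b$ or $b'$.
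\end{remark}

\begin{proof}
Necessity is proved in Section 3. For the other assertions we may take $p=q$. Put
\begin{equation}
b_n(t)=\mathbf 1_{\{\|b(t)\|_{-s,q}\le n\}}P_{1/n}b(t). \label{bn}
\end{equation}
These are smooth drifts, and $b_n\to b$ in $L^q_TW^{-s,q}$. Under (\ref{I}) they converge in $\cE$ by Lemma \ref{embed}, and Proposition \ref{exist} gives (i).

Assume (\ref{II}). Take two energy solutions with the same initial law, and regard their densities $\rho^G,\tilde\rho^G$ as functions on the path space of $B$. Suppose that $\rho^G_r=\tilde\rho^G_r$ for some functional $G$ of the path up to time $r$, and let $\tau>r$. After multiplying $G$ by a constant, we can apply Lemma \ref{dual} to both solutions with $b'=b_n$. The terms at time $r$ cancel, and letting $n\to\infty$ gives
\[
M_{1/\sqrt2}\langle\rho^G_\tau-\tilde\rho^G_\tau,\Phi\rangle=0 .
\]
By injectivity, $\rho^G_\tau=\tilde\rho^G_\tau$. For $G'=G\phi(X_\tau)$ with $\phi\in C(\T^d)$ it follows that $\rho^{G'}_\tau=\phi\rho^G_\tau=\tilde\rho_\tau^{G'}$. Starting from $r=0$ and $G=1$, induction shows that $E[\prod_i\phi_i(X_{t_i})\,|\,B]$ is the same function of $B$ for both solutions. A continuous path starting in $[0,2\pi)^d$ is determined by its projection to $\T^d$, so (ii) holds.

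The convergence of approximations follows from (ii) and Proposition \ref{exist}. In particular, the solution satisfies (\ref{univ}) with $L=\|\mu_0\|_\infty$. Since $M_{1/\sqrt2}$ preserves expectations, Lemma \ref{dual} with $r=0$ and $G=1/L$ gives (\ref{stab}) for smooth $b'$. For general $b'$, compare both solutions with a smooth approximation of $b'$.

Assume (\ref{III}). By Lemma \ref{embed} the sequence (\ref{bn}) is bounded in $\cE^1$ and Cauchy in $\cE$. By Lemma \ref{two}, the solutions $X^n$ built from the same $(X_0,B)$ are Cauchy in probability, uniformly in time. This holds for uniform $X_0$, hence for any initial density. It holds in $\R^d$ as well as on $\T^d$, because the paths are continuous and start at the same point. The limit is a function of $(X_0,B)$, and it is an energy solution by Proposition \ref{exist}. This proves (iii).
\end{proof}

\section{Necessity of the conditions}

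The three propositions of this section complete the proof of Theorem \ref{main}. The initial law is always uniform. For a small $\delta>0$ and $j\ge0$ put
\[
N_j=2^j,\qquad\delta_j=\delta(j+1)^{-2},\qquad h_j=(\delta_j^2/N_j)^{1/H}.
\]
The constants $C$ below do not depend on $\delta$, $j$ or $n$. Let $e_j$ be the first coordinate vector for even $j$ and the second for odd $j$. Let $\osc(I)$ be the oscillation of $B$ on an interval $I$. By self-similarity $E\osc(I)=C|I|^H$, so
\begin{equation}
P(N_j\osc(I)>\delta_j)\le C\delta_j\qquad\text{if }|I|\le4h_j . \label{osc}
\end{equation}
We also use that $\|\psi(Ne_j\cdot x)\|_{-s,p}\le CN^{-s}\|\psi\|_\infty$ for integers $N\ge1$ and $2\pi$-periodic $\psi$ with mean zero.

\begin{proposition}\label{nonunique}
If $1/q+Hs>1-H$, there is $b\in\cD^s_{q,p}\cap L^1_TL^\infty$ with two energy solutions for which the laws of $X$ differ.
\end{proposition}

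\begin{proof}
The drift carries a Fourier mode to infinite frequency faster than the noise can destroy its phase, and then carries it back.

Let $I_0,I_1,\dots$ be consecutive intervals of lengths $h_j$, starting at $0$ and accumulating at $t_*\le T/2$. Let $I_j'$ be the reflection of $I_j$ about $t_*$. Choose smooth, odd, $2\pi$-periodic functions $\psi_j$ with $|\psi_j|\le\pi$ and $\psi_j(z)=z$ for $|z|\le\pi-\delta_j$. Set
\[
v_j(x)=\frac{\psi_j(3N_je_j\cdot x)}{h_jN_{j+1}}\,e_{j+1},
\]
and let $b=-v_j$ on $I_j$, $b=v_j$ on $I_j'$, and $b=0$ otherwise. Then $b$ is divergence-free and belongs to $L^1_TL^\infty$. Also
\[
\|b\|^q_{L^q_TW^{-s,p}}\le C\sum_jh_j^{1-q}N_j^{-q(1+s)}<\infty,
\]
because $(q-1)/H<q(1+s)$.

The interval $J_n=\{t_*\}\cup\bigcup_{j\ge n}(I_j\cup I'_j)$ has length at most $4h_n$. Let $b_n^\pm=b$ outside $J_n$. On $J_n$ let $b_n^+=0$ and $b_n^-=\pi(N_n|J_n|)^{-1}e_n$. These are smooth drifts, and both sequences converge to $b$ in $L^1_TL^1$. Let $X$ be the solution for $b_n^\pm$, and put $k_j=N_je_j+N_{j+1}e_{j+1}$. Then
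\[
k_{j+1}-k_j=3N_je_j,\qquad k_j\cdot e_{j+1}=k_{j+1}\cdot e_{j+1}=N_{j+1}.
\]

Fix $j<n$, write $I_j=[t,t']$, and let $z=3N_je_j\cdot X_t$, which is uniform modulo $2\pi$. Outside an event of probability $C\delta_j$, we have $N_j\osc(I_j)\le\delta_j$ and $z$ is at distance more than $4\delta_j$ from $\pi+2\pi\Z$. During $I_j$ the coordinate $e_j\cdot X$ is moved only by the noise. So the time average of $\psi_j(3N_je_j\cdot X)$ over $I_j$ is then $z+O(\delta_j)$ modulo $2\pi$, and
\[
k_{j+1}\cdot X_{t'}=k_{j+1}\cdot X_t-z+O(\delta_j)=k_j\cdot X_t+O(\delta_j)\pmod{2\pi}.
\]
Thus $E|e^{ik_{j+1}\cdot X_{t'}}-e^{ik_j\cdot X_t}|\le C\delta_j$. The same holds on $I'_j$ with $k_j$ and $k_{j+1}$ exchanged. Across $J_n$, the quantity $e^{ik_n\cdot X}$ is multiplied by $\pm1$, up to an error $C\delta_n$ in $L^1(\Omega)$, by (\ref{osc}). Summing the errors,
\[
E\big|e^{ik_0\cdot X_{2t_*}}\mp e^{ik_0\cdot X_0}\big|\le C\delta .
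\]
By Proposition \ref{exist}, for each sign there is an energy solution for $b$ satisfying this inequality. If $C\delta<1$, no law satisfies both.
\end{proof}

The other two examples use random shears. Let $e,e'$ be the first two coordinate vectors, in either order. Let $I_j$ now be an interval with left endpoint $t_j$, divided into $m_j$ intervals $I_{j,l}$ of length $h_j$. A \emph{block} of amplitude $A_j$ is the field
\[
b(t,x)=A_j\operatorname{Re}\big(\xi_{j,l}e^{iN_je\cdot x}\big)e',\qquad t\in I_{j,l}.
\]
The real and imaginary parts of the $\xi_{j,l}$ are independent standard normal variables, independent of $(X_0,B)$. A sum of blocks on disjoint intervals belongs almost surely to $\cD^s_{q,p}$ if
\begin{equation}
\sum_j|I_j|A_j^qN_j^{-sq}<\infty . \label{sum}
\end{equation}
If $N_je\cdot X_{t_j}=\varphi$, the displacement caused by the drift during $I_j$ is $D_j(\varphi)e'$, where
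\[
D_j(\varphi)=A_j\operatorname{Re}\Big(e^{i\varphi}\sum_l\xi_{j,l}c_{j,l}\Big),\qquad c_{j,l}=\int_{I_{j,l}}e^{iN_je\cdot(B_t-B_{t_j})}\,dt .
\]
Put $\Sigma_j^2=\sum_l|c_{j,l}|^2$. Given $B$, the variables $D_j(\varphi)$ and $D_j(\varphi)-D_j(\varphi')$ are centered Gaussian, with standard deviations $A_j\Sigma_j$ and $A_j\Sigma_j|e^{i\varphi}-e^{i\varphi'}|$. We have $|c_{j,l}|\ge h_j/2$ whenever $N_j\osc(I_{j,l})\le1$. By (\ref{osc}) and Markov's inequality for the number of exceptional indices $l$,
\begin{equation}
P\big(\Sigma_j^2<|I_j|h_j/8\big)\le C\delta_j . \label{var}
\end{equation}

\begin{proposition}
If (\ref{I}) fails, some $b\in\cD^s_{q,p}$ has no energy solution.
\end{proposition}

\begin{proof}
Use blocks on disjoint intervals, all with the same $e,e'$, and with $A_j=(|I_j|h_j)^{-1/2}$. If $1/q+Hs>1$, take $m_j=1$. Otherwise $s>\sigma$, and we take $m_j=\lceil\delta_j/h_j\rceil$. Up to powers of $j+1$, the terms of (\ref{sum}) are of order $N_j^{(q-1)/H-sq}$ and $N_j^{q(\sigma-s)}$, respectively. So (\ref{sum}) holds.

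For any energy solution, (E4) shows that $e\cdot Y$ is constant and that the increment of $e'\cdot Y$ over $I_j$ is $D_j(N_je\cdot(X_0+B_{t_j}))$. These increments tend to zero by continuity. If a solution existed for almost every $\xi$, they would tend to zero almost surely under the joint law of $(\xi,X_0,B)$. But given $(X_0,B)$ they are Gaussian, and by (\ref{var}) their variance is at least $1/8$ with probability tending to one. This is a contradiction.
\end{proof}

\begin{proposition}\label{nonstrong}
If (\ref{II}) holds and $s>\sigma-1$, then for some $b\in\cD^s_{q,p}$ the energy solution is not strong.
\end{proposition}

\begin{proof}
Take $m_j=\lceil\delta_j/h_j\rceil$ for $j\ge1$, and place $I_{j+1}$ immediately to the left of $I_j$, so that the intervals accumulate at $0$. On $I_j$ use the block with $e=e_j$, $e'=e_{j-1}$ and
\[
A_j=\frac{\sqrt8}{\delta_jN_{j-1}\sqrt{|I_j|h_j}} .
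\]
Up to a power of $j+1$ this is of order $N_j^{\sigma-1}$, so (\ref{sum}) holds. Let $X^n$ be the solution when only the blocks $j\le n$ are retained.

Suppose that for almost every $\xi$ the energy solution is strong, say $X=F_\xi(X_0,B)$. Then $(X_0,B,X^n)$ converges in law to $(X_0,B,F_\xi(X_0,B))$. Approximating $F_\xi$ in probability by continuous maps, we see that $X^n\to F_\xi(X_0,B)$ in probability. Hence $X^{n+1}-X^n\to0$ in probability under the joint law of $(\xi,X_0,B)$.

For $0\le j\le n$ let $\vartheta_j$ be the value of $N_je_j\cdot(X^{n+1}-X^n)$ at the right endpoint of $I_{j+1}$, and let $\Omega_j=\{|e^{i\vartheta_j}-1|\ge\delta_j\}$. For $1\le j\le n$, condition on $X_0$, $B$ and the blocks with index greater than $j$. Then $\vartheta_{j-1}$ is Gaussian with standard deviation $N_{j-1}A_j\Sigma_j|e^{i\vartheta_j}-1|$. This is at least $1$ on $\Omega_j$, outside the event in (\ref{var}). A Gaussian variable with variance at least $1$ has a density modulo $2\pi$ bounded by an absolute constant. Therefore $P(\Omega_j\setminus\Omega_{j-1})\le C\delta_{j-1}$.

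Likewise $\vartheta_n$ has conditional standard deviation $N_nA_{n+1}\Sigma_{n+1}$, so $P(\Omega_n^c)\le C\delta_n$. It follows that $P(\Omega_0)\ge1-C\delta$ for every $n$. For small $\delta$ this is a contradiction.
\end{proof}

\section{Bismut-Elworthy-Li formula}

Assume (\ref{II}) and let $b\in\cD^s_{q,p}$. For $r<T$ let $X^r$ be the energy solution on $[r,T]$ with uniform initial law. Conditioning on $X^r_r=x$ defines the solution $X^{r,x}$ for almost every $x$. By Proposition \ref{nonstrong}, $X^{r,x}$ need not be a function of the noise, so a weight built from the derivative of the flow is not available. We use the transition density instead.

\begin{theorem}[Bismut-Elworthy-Li formula]\label{BEL}
For every $r<T$ the law of $(X^r_r,X^r_T)$ has a bounded density $\Gamma_r(x,y)$. For almost every $r$ the following holds. For all $\Phi\in L^2(\T^d)$ the function $x\mapsto E[\Phi(X_T^{r,x})]$ belongs to $W^{\sigma,2}$, and for every multi-index with $|\alpha|\le\frac1{2H}$,
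\begin{equation}
\partial^\alpha_xE[\Phi(X^{r,x}_T)]=E\big[\Phi(X_T^{r,x})\,\pi^\alpha_{r,x}\big]\quad\text{for a.e. }x,\qquad
\pi^\alpha_{r,x}=\frac{\partial_x^\alpha\Gamma_r}{\Gamma_r}(x,X^{r,x}_T). \label{formula}
\end{equation}
For $0<\delta<T$ there is a constant $C_\delta=C(H,d,T,\delta)$, independent of $b$, such that
\[
\int_0^{T-\delta}\!\!\int_{\T^d}\Big(\sum_{|\alpha|=1}E|\pi^\alpha_{r,x}|^2+\sum_{|\alpha|\le\sigma}\big(E|\pi^\alpha_{r,x}|\big)^2\Big)\,dx\,dr\le C_\delta .
\]
\end{theorem}

\begin{remark}
If $b$ does not depend on time, then $\Gamma_r$ depends only on $T-r$. The formula then holds for $r=0$ and almost every maturity $T$. The variable $\pi^\alpha_{r,x}$ is the conditional expectation given $X_T^{r,x}$ of any other weight, and so has the least variance; compare \cite{F}.
\end{remark}

\begin{proof}
We show that $\Gamma_r\le C_\delta$ for $r\le T-\delta$, and that
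\begin{equation}
\int_0^{T-\delta}\!\!\int_{\T^d}\Big(\|\Gamma_r(\cdot,y)\|^2_{\sigma,2}+\int_{\T^d}\frac{|\nabla_x\Gamma_r|^2}{\Gamma_r}\,dx\Big)\,dy\,dr\le C_\delta . \label{kernel}
\end{equation}
This suffices. Indeed, we can then differentiate $\int\Gamma_r(x,y)\Phi(y)dy$ under the integral sign. The weak derivatives of a Sobolev function vanish almost everywhere on its zero set, which gives (\ref{formula}). The bounds on the weights follow from (\ref{kernel}).

Let $b$ first be smooth. As the flow preserves volume, $\Gamma_{T-t}(\cdot,y)$ is the density of the inverse flow
\[
\check X_t=y-\int_0^tb(T-u,\check X_u)\,du+\check B_t,\qquad\check B_t=B_{T-t}-B_T .
\]
The process $\check B$ is a fractional Brownian motion. By Lemma \ref{angle}(c) we may write $\check B=cW+R$, with $W$ a Brownian motion independent of $R$. Given $R$, the density $m_t$ of $\check X_t-R_t$ solves $\partial_tm=\frac{c^2}2\Delta m-\tilde b\cdot\nabla m$ for a smooth drift $\tilde b$. Nash's argument \cite{Na} uses only the $L^1$ bound and the energy identity for this equation and its adjoint, and these do not involve $\tilde b$. It gives $m_t\le K_\delta$ for $t\ge\delta$, with $K_\delta$ independent of $\tilde b$ and $y$. The entropy identity then gives
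\[
\frac{c^2}2\int_\delta^T\!\!\int\frac{|\nabla m_t|^2}{m_t}\,dx\,dt\le\int m_\delta\log m_\delta\,dx\le\log K_\delta .
\]
Fisher information is convex and translation invariant. Averaging over $R$ proves the bound on $\Gamma_r$ and the bound on the second term of (\ref{kernel}).

The increments of $W$ after time $\delta$ are independent of $(R,\check X_\delta)$. So the conditional density of $\check X_\delta$ given the increments of $\check B$ after time $\delta$ is at most $K_\delta$. Hence the law of $\check X$ on $[\delta,T]$, modulo $2\pi$, is at most $K_\delta$ times the law of the solution started from an independent uniform variable. Now (\ref{L2}) and duality bound the first term of (\ref{kernel}).

For general $b$ use the approximations (\ref{bn}). By Theorem \ref{main} and the uniform bound, their kernels converge to $\Gamma$ weakly in $L^2([0,T-\delta]\times\T^{2d})$. Both functionals in (\ref{kernel}) are convex and lower semicontinuous, so the estimates pass to the limit.
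\end{proof}

\section{Application: Particles in flows of finite energy}

When $b$ is a function, the equation has its ordinary meaning,
\begin{equation}
X_t=X_0+\int_0^tb(r,X_r)\,dr+B_t, \label{ord}
\end{equation}
and the energy condition can be removed from the uniqueness statement.

\begin{theorem}\label{fluid}
Let $p>\frac1{1-H}$, let $b\in L^p([0,T]\times\T^d)$ be divergence-free, and let $X_0$ have a bounded density. Then (\ref{ord}) has a strong solution satisfying (E1) and (E2). It is pathwise unique and unique in law among all solutions with these two properties, and Theorem \ref{BEL} applies to it. For every $1<p<\frac1{1-H}$, uniqueness in law in this class fails for some divergence-free $b\in L^p([0,T]\times\T^d)$.
\end{theorem}

\begin{proof}
For $b\in L^1_TL^1$, (E2) gives $E\int_0^T|P_\varepsilon b-b|(t,X_t)dt\to0$. So under (E2), condition (E4) is equivalent to (\ref{ord}). By Theorem \ref{main} and Proposition \ref{nonunique} with $s=0$ and $q=p$, it remains to show that (E1), (E2) and (\ref{ord}) imply (E3) when $p>\frac1{1-H}$. We may assume $p\le2$.

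Let $\rho=\rho^G$, and let $\mathcal T_{u,t}f=f(\cdot-B_t+B_u)$. Apply the chain rule to $u\mapsto\phi(Y_u+B_t)$, multiply by $G$ and condition on $B$. This gives
\[
\rho_t=\mathcal T_{r,t}\rho_r-\int_r^t\mathcal T_{u,t}\operatorname{div}(b_u\rho_u)\,du .
\]
Apply $M_\theta$, and write the result as $M_\theta\rho_t=f_t+g_t$, in the same order. In the expectation defining $M_\theta$, condition first on the auxiliary noise up to time $u$. This fixes $\rho_u$. By Lemma \ref{angle}(b), it turns $\mathcal T_{u,t}$ into $P_{c(t-u)^{2H}}$ composed with an average of translations, where $c=c(H,\theta)>0$.

In particular $|\hat f_t(k)|\le e^{-c|k|^2(t-r)^{2H}}M_\theta|\hat\rho_r(k)|$, so $E\int_r^T\|f_t\|^2_{\sigma,2}dt<\infty$. Since $\rho$ is bounded, we also have
\[
\|\Delta_jg_t\|_p\le C\int_r^t2^je^{-c'4^j(t-u)^{2H}}\|b_u\|_p\,du .
\]
Young's inequality gives $\int_r^T\|\Delta_jg_t\|^p_pdt\le C2^{-jp(1/H-1)}$. The function $g=M_\theta\rho-f$ is bounded, so $\|\Delta_jg_t\|_2^2\le C\|\Delta_jg_t\|_p^p$. As $p(1/H-1)>2\sigma$, the sum $\sum_j2^{2j\sigma}\int_r^T\|\Delta_jg_t\|_2^2dt$ has a deterministic bound. This proves (E3).
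\end{proof}

\begin{remark}
Since $\frac1{1-H}<2$, Theorem \ref{fluid} applies to every periodic weak solution of the incompressible Euler or Navier-Stokes equations with finite energy, in every dimension and for every $H<\frac12$. At $p=\frac1{1-H}$, Theorem \ref{main} still gives strong well-posedness among energy solutions.
\end{remark}

\section{Appendix}

We first prove the facts about fractional Brownian motion used above. For fixed $t$ write $B^-=B|_{[0,t]}$ and $B^+=(B_u-B_t)_{t\le u\le T}$.

\begin{lemma}\label{angle}
Put $\kappa=(1-2H)\int_0^1x^{-H}(1-x)^{-H}dx$. Then $\kappa<1$, and the following hold.
\begin{itemize}
\item[(a)] The correlation between a linear functional of $B^-$ and a linear functional of $B^+$ is at most $\kappa$ in absolute value.
\item[(b)] For $u<t$, the conditional variance of $B^i_t$ given $B|_{[0,u]}$ is at least $(1-\kappa^2)(t-u)^{2H}$.
\item[(c)] On $[0,T]$, $B$ has the law of $cW+R$, where $c^2=HT^{2H-1}$, $W$ is a Brownian motion and $R$ is an independent continuous Gaussian process.
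\end{itemize}
\end{lemma}

\begin{proof}
The strict Cauchy-Schwarz inequality gives $\kappa<(1-2H)\int_0^1x^{-2H}dx=1$. It suffices to treat one component. For step functions $g$ supported in $[0,T]$,
\[
\operatorname{Var}\int g\,dB=\frac{H(1-2H)}2\iint_{\R^2}|g(u)-g(v)|^2|u-v|^{2H-2}\,du\,dv .
\]
Indeed, both quadratic forms give $|I|^{2H}$ for the indicator of an interval $I$, and this determines them. If $g$ vanishes on one side of $t$, we keep only the pairs $u,v$ separated by $t$ and obtain
\begin{equation}
\operatorname{Var}\int g\,dB\ge H\int g(u)^2|u-t|^{2H-1}\,du . \label{hardy}
\end{equation}
If $g$ vanishes after $t$ and $h$ vanishes before $t$, the covariance of $\int g\,dB$ and $\int h\,dB$ is
\[
-H(1-2H)\int_0^\infty\!\!\int_0^\infty g(t-u)h(t+v)(u+v)^{2H-2}\,du\,dv .
\]
Apply the Cauchy-Schwarz inequality with the weights $(u/v)^H$ and $(v/u)^H$, and use
\[
(1-2H)\int_0^\infty(u/v)^H(u+v)^{2H-2}\,dv=\kappa u^{2H-1}.
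\]
Together with (\ref{hardy}) this proves (a), and (b) follows from (a). By (\ref{hardy}) with $t=0$, the covariance of $B$ minus that of $cW$ is nonnegative definite. A Gaussian process $R$ with this covariance has a continuous version by Kolmogorov's criterion. This proves (c).
\end{proof}

\begin{lemma}\label{decouple}
Let $\theta^2=(1+\kappa)/2$. For each $t$ there is a coupling $(w^-,w^+)$ of the laws of $B^-$ and $B^+$ such that, for all bounded $L^2(\T^d)$-valued functionals $F$ of $B^-$ and $F'$ of $B^+$,
\[
E\big|M_{1/\sqrt2}\langle F,F'\rangle\big|\le E\big|\langle M_\theta F(w^-),M_\theta F'(w^+)\rangle\big| .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{angle}(a) there is a Gaussian pair $(\xi^-,\xi^+)$ with the same marginals as $(B^-,B^+)$ and with cross-covariance multiplied by $1/\kappa$. Let $\eta^\pm$ be copies of $B^\pm$, and take $B$, $(\xi^-,\xi^+)$, $\eta^-$ and $\eta^+$ independent. The two processes $\sqrt\kappa\,\xi^\pm+\sqrt{1-\kappa}\,\eta^\pm$ have the joint law of $(B^-,B^+)$. They can therefore serve as the auxiliary noise in $M_{1/\sqrt2}$. Put $w^\pm=(B^\pm+\sqrt\kappa\,\xi^\pm)/\sqrt{1+\kappa}$, which has the law of $B^\pm$. Then
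\[
\frac1{\sqrt2}\big(B^\pm+\sqrt\kappa\,\xi^\pm+\sqrt{1-\kappa}\,\eta^\pm\big)=\theta w^\pm+\sqrt{1-\theta^2}\,\eta^\pm .
\]
Integrating out $\eta^-$ and $\eta^+$ gives $M_{1/\sqrt2}\langle F,F'\rangle(B)=E[\langle M_\theta F(w^-),M_\theta F'(w^+)\rangle\,|\,B]$, and the claim follows.
\end{proof}

The remaining lemmas are deterministic. The first one is the origin of condition (\ref{II}).

\begin{lemma}\label{flux}
Assume (\ref{II}). Let $\rho,u\in W^{\sigma,2}$ with $|\rho|,|u|\le1$, and put $A=1+\|\rho\|^2_{\sigma,2}+\|u\|^2_{\sigma,2}$. Then for every smooth divergence-free $g$,
\[
|\langle\rho,g\cdot\nabla u\rangle|\le C\|g\|_{-s,q}\,A^{1-1/q}.
\]
\end{lemma}

\begin{proof}
By mollification we may take $\rho,u$ smooth. Put $u^*=\sup_j2^{j(\sigma-1)}|\nabla\Delta_ju|$, so that $\|u^*\|_2\le CA^{1/2}$. Since $\sigma>1$,
\[
|\nabla u|\le\sum_j\min\big(C2^j,2^{j(1-\sigma)}u^*\big)\le C(u^*)^{1/\sigma}.
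\]
Hence $\|\nabla u\|_{1/H}\le CA^H$, and the same holds for $\rho$.

Let $J$ be the projection of $\rho\nabla u$ onto divergence-free fields. Then $\langle\rho,g\cdot\nabla u\rangle=\langle g,J\rangle$ and $\|J\|_{1/H}\le CA^H$. Moreover
\[
\Delta J_j=\sum_i\partial_i\big(\partial_i\rho\,\partial_ju-\partial_j\rho\,\partial_iu\big).
\]
Let $1/r_1=\frac12+H<1$. The fractional Leibniz rule (see \cite{BOZ} for the torus) states that
\[
\|ff'\|_{\sigma-1,r_1}\le C\big(\|f\|_{\sigma-1,2}\|f'\|_{1/H}+\|f\|_{1/H}\|f'\|_{\sigma-1,2}\big).
\]
By elliptic regularity we get $\|J\|_{\sigma,r_1}\le CA^{1/2+H}$. Complex interpolation between the two bounds on $J$, with parameter $s/\sigma\in[0,1]$, gives
\[
\|J\|_{s,r}\le CA^{1/r},\qquad\frac1r=H+Hs .
\]
By (\ref{II}) we have $1/r\le1-1/q$. Since $A\ge1$, the claim follows by duality.
\end{proof}

\begin{lemma}\label{embed}
The space $L^q_TW^{-s,q}$ embeds continuously into $\cE$ under (\ref{I}), and into $\cE^1$ under (\ref{III}).
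\end{lemma}

\begin{proof}
We show that under (\ref{I}) it embeds into $L^1_T\mathcal B^0_{1,1}+L^2_TW^{-\sigma,2}$. This gives the first claim. It also gives the second, because (\ref{III}) for $(q,s)$ is (\ref{I}) for $(q,s+1)$.

The case $q\ge2$ is immediate. If $q<2$, we may increase $s$ to $2\sigma(1-1/q)\in(0,\sigma)$. Let $f$ have norm one. By the Littlewood-Paley inequality, $f^*=\sup_j2^{-js}|\Delta_jf|$ satisfies $\|f^*\|_{L^q_TL^q}\le C$. Let $f'_j=\mathbf 1_{\{(f^*)^q>2^{2j\sigma}\}}\Delta_jf$ and $f''_j=\Delta_jf-f'_j$. Summing geometric series,
\[
\sum_j|f_j'|\le C(f^*)^{1+qs/(2\sigma)}=C(f^*)^q,\qquad
\sum_j2^{-2j\sigma}|f''_j|^2\le C(f^*)^{2-q(\sigma-s)/\sigma}=C(f^*)^q .
\]
Let $\tilde\Delta_j$ be enlarged blocks with $\tilde\Delta_j\Delta_j=\Delta_j$. Then $f=\sum_j\tilde\Delta_jf'_j+\sum_j\tilde\Delta_jf''_j$ is the required decomposition.
\end{proof}

\begin{lemma}\label{lusin}
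In each of the following cases, $|u(x)-u(x')|\le C_d|x-x'|_*(m(x)+m(x'))$ for $x,x'$ outside a null set.
\begin{itemize}
\item[(a)] $u:\T^d\to\R^n$ is smooth and $m$ is the Hardy-Littlewood maximal function of $|\nabla u|$. Here $C_d$ does not depend on $n$.
\item[(b)] $u\in\mathcal B^1_{1,1}$ and $m$ is a suitable function with $\|m\|_1\le C\|u\|_{\mathcal B^1_{1,1}}$.
\end{itemize}
\end{lemma}

\begin{proof}
For scalar $u$, part (a) is classical and holds at all points; see \cite[Appendix A]{CD}. For general $n$ apply it to $u\cdot e$ for all unit vectors $e$. For (b) take $m=\sum_jm_j$, where
\[
m_j(x)=2^j|\Delta_ju(x)|+\sup_{|z|\le2^{-j}}|\nabla\Delta_ju(x+z)| .
\]
The inequality holds for $\Delta_ju$ and $m_j$, as one sees by treating distances above and below $2^{-j}$ separately. The identity $\Delta_ju=\tilde\Delta_j\Delta_ju$ and the decay of the kernel of $\tilde\Delta_j$ give $\|m_j\|_1\le C2^j\|\Delta_ju\|_1$.
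\end{proof}

\end{document}
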